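\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newcommand\R{\mathbb{R}}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\calE{\mathcal E}
\newcommand\calP{\mathcal P}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{con}{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[Multilinear restriction and Knapp examples]{Optimal $L^2$ multilinear restriction estimates for general submanifolds and the role of Knapp examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multilinear restriction estimates are usually proved under transversality and curvature assumptions. For products in $L^2$ we remove all such assumptions. For arbitrary smooth submanifolds, of any dimension and codimension, the best constant on a ball of radius $R$ is obtained, up to a factor $R^\epsilon$, by testing on convex sets. It follows that Oberlin's condition governs the linear $L^2\to L^q$ estimate whenever $q$ is an even integer, and that it locates the Stein--Tomas exponent of every submanifold with an error less than $2$. We prove the same testing principle for multilinear $X^{s,b}$ estimates in one space dimension and for bilinear ones in two.
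\end{abstract}

\maketitle

\section{Introduction}

Restriction theory asks how the geometry of a submanifold controls the size of the waves whose frequencies lie on it. For $j=1,\dots,s$ let $\Sigma_j:[0,1]^{n_j}\to\R^d$ be a smooth map, let $\sigma_j$ be the image of Lebesgue measure under $\Sigma_j$, and put
\[
\calE_jf(x)=\int e^{ix\cdot\xi}f(\xi)\,d\sigma_j(\xi).
\]
If $\Sigma_j$ is an embedding then $\sigma_j$ is comparable to surface measure, and every compact submanifold is a finite union of such pieces. We are concerned with the estimate
\begin{equation}\label{MRE}
\Big\|\prod_{j=1}^s\calE_jf_j\Big\|_{L^p}\le C\prod_{j=1}^s\|f_j\|_{L^2(\sigma_j)} .
\end{equation}

For $s=1$ and a hypersurface with non-vanishing Gaussian curvature, the range of $p$ is given by the Stein--Tomas theorem, see \cite{St}. Greenleaf \cite{Gr} deduced an estimate from any rate of decay of $\widehat{\sigma_1}$, but his exponent is not sharp in general. For analytic hypersurfaces in $\R^3$ the sharp range was found by Ikromov and M\"uller \cite{IM}, through a long analysis of Newton polyhedra. In higher dimension or codimension the sharp results concern particular classes, such as curves \cite{Dr}, convex hypersurfaces of finite type \cite{Io} and certain quadratic surfaces \cite{CMP,DV}.

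For $s=2$, Wolff \cite{Wo} and Tao \cite{Ta2} proved the sharp estimates for transversal pieces of the cone and of the paraboloid, and Lee \cite{Lee} treated curvatures of mixed sign. Bejenaru \cite{Be1} unified these results by a condition on the shape operators. Surfaces of higher codimension were studied in \cite{BLL}. For $s\ge3$ we refer to \cite{BCT,Be2} and to the recent works \cite{BC,Te}. These theorems give sufficient conditions, and each assumes some form of non-degeneracy.

The aim set in \cite{Be1} is a theory for general surfaces in which the role of the geometry is fully understood. There is a natural candidate for the answer, since \eqref{MRE} can always be tested on functions supported in translates of one convex set. These are the Knapp examples. In the linear case they lead to the condition $\sigma_1(B)\les|B|^{2/p}$ for convex $B$, introduced by Oberlin \cite{Ob} and studied by Gressman \cite{Gre}. We show that for $p=2$, and every $s$, there is no other obstruction. This case is elementary for two transversal hypersurfaces. Without transversality it contains the linear problem at every even exponent.

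By a \emph{body} we mean a compact convex set with non-empty interior which is symmetric about the origin. Define
\begin{equation}\label{KR}
K(R)^2=\sup\frac1{|B|}\prod_{j=1}^s\sigma_j(\zeta_j+B),
\end{equation}
where the supremum is over all $\zeta_j\in\R^d$ and all bodies $B\supset B(0,1/R)$. Our main result is the following.

\begin{theo}\label{mainT}
Let $s\ge2$ and let $\Sigma_1,\dots,\Sigma_s$ be arbitrary smooth maps as above. For every $\epsilon>0$ and $R\ge1$,
\begin{equation}\label{mainE}
\Big\|\prod_{j=1}^s\calE_jf_j\Big\|_{L^2(B(0,R))}\le C_\epsilon R^\epsilon K(R)\prod_{j=1}^s\|f_j\|_{L^2(\sigma_j)} .
\end{equation}
Conversely, the best constant in this inequality is $\ges K(R)$.
\end{theo}

For one map $\Sigma:[0,1]^n\to\R^d$ with $n<d$, let $q_c$ be the infimum of those $q$ for which $\calE:L^2(\sigma)\to L^q(\R^d)$ is bounded. Let $q_K$ be the infimum of those $q$ for which $\sigma(\zeta+B)\le C_q|B|^{2/q}$ for all $\zeta$ and all bodies $B$.

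\begin{corol}\label{corL}
In every dimension and codimension, $q_K\le q_c\le2\lceil q_K/2\rceil$. In particular $q_c=q_K$ whenever $q_K$ is an even integer.
\end{corol}

To our knowledge neither statement was known in this generality, even for analytic hypersurfaces in $\R^4$.

We derive Theorem \ref{mainT} from a result on weighted convolutions, which is of independent interest. Given $k\ge3$ positive weights $w_j$ on $\R^d$, put $d\mu_j=w_j\,d\xi$ and
\[
\Lambda(f_1,\dots,f_k)=\int_{\xi_1+\dots+\xi_k=0}\ \prod_{j=1}^kf_j(\xi_j)w_j(\xi_j)\,d\xi_1\cdots d\xi_{k-1}.
\]
Tao \cite{Ta1} studied such forms systematically, because their bounds are the multilinear $X^{s,b}$ estimates of dispersive theory. Important instances appear in \cite{FK,BCW,BHT}. We fix parameters $m\ge1$ and $R\ge2$ and make two assumptions.

\begin{con}[algebraicity]
Each $\mu_j$ is a semialgebraic measure of complexity at most $m$. This means that it is the image, under a polynomial map of degree at most $m$, of Lebesgue measure on a subset of $\R^N$, $N\le m$, defined by a Boolean combination of at most $m$ polynomial inequalities of degree at most $m$.
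\end{con}

\begin{con}[moderate variation]
For $\xi,\xi'\in B(0,2)$ we have $R^{-m}\le w_j(\xi)\le R^m$, and $w_j(\xi)\le m\,w_j(\xi')$ if $|\xi-\xi'|\le R^{-m}$.
\end{con}

We call these conditions {\bf C1} and {\bf C2}. Any semialgebraic function $w_j$ satisfies {\bf C1}, as one sees by projecting the region under its graph. The Knapp constant of $\Lambda$ is
\[
\kappa=\sup\frac{\Lambda(1_{\zeta_1+B},\dots,1_{\zeta_k+B})}{\prod_j\mu_j(\zeta_j+B)^{1/2}},
\]
where $B$ runs over all bodies and the sets $\zeta_j+B$ lie in $B(0,2)$.

\begin{theo}\label{mainW}
Assume {\bf C1}, {\bf C2} and one of the following:
\begin{enumerate}[\rm(i)]
\item $w_k$ is constant, with $d$ and $k$ arbitrary;
\item $d\le2$;
\item $d=3$ and $k=3$.
\end{enumerate}
Then for every $\epsilon>0$ and all $f_j$ supported in $B(0,1)$,
\[
|\Lambda(f_1,\dots,f_k)|\le C(\epsilon,m,k,d)\,R^\epsilon\,\kappa\prod_{j=1}^k\|f_j\|_{L^2(\mu_j)} .
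\]
\end{theo}

Let $\varphi_1,\dots,\varphi_k:\R^n\to\R$ be semialgebraic functions whose Lipschitz constants on $B(0,R)$ grow at most polynomially in $R$. Polynomials, $|\xi|$ and $\la\xi\ra$ are examples. Write $\|u\|_{X_j^{a,b}}=\|\la\xi\ra^a\la\tau-\varphi_j(\xi)\ra^b\hat u\|_{L^2}$.

\begin{corol}\label{corX}
Let $n=1$ and $k\ge3$, or $n=2$ and $k=3$, and let $a_j,b_j$ be rational. Suppose that
\[
\Big|\int_{\R^{n+1}}u_1\cdots u_k\Big|\le C\prod_{j=1}^k\|u_j\|_{X_j^{a_j,b_j}}
\]
holds whenever $\hat u_j=\la\xi\ra^{-2a_j}\la\tau-\varphi_j(\xi)\ra^{-2b_j}1_{\zeta_j+B}$ for a body $B$ and points $\zeta_j$. Then, for every $\epsilon>0$, it holds for all Schwartz functions with $(a_j+\epsilon,b_j+\epsilon)$ in place of $(a_j,b_j)$ and a larger constant.
\end{corol}

We now describe the ideas in the proof, and their sources.

{\bf Compactness in place of resolution of singularities.} We never classify the degeneracies of the surfaces. We choose the body on which the estimate is worst, after a small penalty for its volume, and rescale it to unit size. This is a form of the induction on scales of \cite{Wo}. Along a sequence of counterexamples the integrand of $\Lambda$ converges to a probability measure $\lambda$, and we show that $\lambda$ vanishes on every semialgebraic set.

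{\bf Invariance at all small scales.} The rescaled measures may have a complicated microscopic structure. We show that they are nevertheless nearly invariant, at every small scale, along the strata of one fixed stratification. The proof uses localizations of polynomials in the spirit of H\"ormander \cite[\S10.2]{Ho}, and an elementary substitute for the results of \cite{CLR} on volumes. Where the strata are transversal, an iteration over scales like the one in \cite{Gu1} gives the Knapp bound directly.

{\bf The second fundamental form.} Where transversality fails, the strata have a common normal. Its level sets lie in hyperplanes, a classical fact in the theory of secant varieties, see \cite{CC}. We show that the second fundamental forms in this normal direction have an isotropic subspace. An isotropic subspace has at most half the dimension, and this half matches the exponent of $L^2$. Polynomial partitioning \cite{GK,Gu2} then splits $\Lambda$ into thin slabs with only a constant loss.

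The results stop short of a full solution of \eqref{MRE}. The proof uses the positivity of $\Lambda$. It does not reach products in $L^p$ with $p<2$, it does not decide whether $q_c=q_K$ in general, and it does not remove the factor $R^\epsilon$. The remark at the end of Section \ref{SF} explains the restriction on $d$ in Theorem \ref{mainW}(iii).

The rest of the introduction discusses the Knapp condition, proves the corollaries and fixes notation. Section \ref{SR} reduces both theorems to Proposition \ref{keyP}. Section \ref{SM} studies semialgebraic measures at small scales, Section \ref{SF} contains the differential geometry, and Section \ref{SI} proves Proposition \ref{keyP}.

\subsection{Reading the geometric condition}
Let $f_j=1_{\zeta_j+B}$. Then $|\calE_jf_j|\ge\frac12\sigma_j(\zeta_j+B)$ on the polar body $B^*$. We have $|B^*|\approx|B|^{-1}$, and $B^*\subset\overline{B(0,R)}$ when $B\supset B(0,1/R)$. This proves the last assertion of Theorem \ref{mainT}. The same test shows that $q_K\le q_c$.

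Transversality enters \eqref{KR} through the requirement that one body serve all the surfaces. Curvature enters through the size of each factor. For the graph of a function $\varphi$ on $[0,1]^{d-1}$, the condition $\sigma(\zeta+B)\les|B|^{2/q}$ is equivalent to
\[
|\{\xi\in P\cap[0,1]^{d-1}:|\varphi(\xi)-\ell(\xi)|\le\delta\}|\les(\delta|P|)^{2/q}
\]
for all parallelepipeds $P$, affine functions $\ell$ and $\delta>0$. No oscillatory integral and no adapted coordinate system is involved.

\subsection{Consequences of the main theorems}

\begin{proof}[Proof of Corollary \ref{corL}]
Small balls show that $q_K\ge2d/n>2$. Suppose that $q_K\le2s$. With all $\Sigma_j=\Sigma$ we have $K(R)\les_\epsilon R^\epsilon$, so Theorem \ref{mainT} gives $\|\calE f\|_{L^{2s}(B(0,R))}\les_\epsilon R^\epsilon\|f\|_{L^2(\sigma)}$.

Next, $\Sigma$ is of finite type. Indeed, if all derivatives of $\omega\cdot\Sigma$ vanished at a point for some $\omega\ne0$, a slab of thickness $\delta$ would have measure $\ges_N\delta^{1/N}$ for every $N$, and $q_K$ would be infinite. Van der Corput's lemma along lines therefore gives $|\calE1(x)|\les|x|^{-c}$ for some $c>0$, see \cite[Ch.~VIII]{St}.

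Decompose the kernel $\calE1$ of $\calE\calE^*$ smoothly into pieces supported where $|x|\approx2^l$. The $l$-th piece maps $L^1$ to $L^\infty$ with norm $\les2^{-cl}$. It maps $L^{(2s)'}$ to $L^{2s}$ with norm $\les_\epsilon2^{\epsilon l}$, as one sees by localizing to cubes of side $2^l$ and writing the cutoff as an average of modulations. Interpolation and summation give the estimate for every $q>2s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corX}]
Let $w_j=\la\xi\ra^{-2a_j}\la\tau-\varphi_j(\xi)\ra^{-2b_j}$ and $\hat u_j=f_jw_j$, so that $\|u_j\|_{X_j^{a_j,b_j}}=\|f_j\|_{L^2(\mu_j)}$. The weights $w_j(R\,\cdot)$ satisfy {\bf C1} and {\bf C2} with $m$ independent of $R$. By Theorem \ref{mainW}, the estimate holds with a loss $R^{\epsilon'}$, for any $\epsilon'>0$, when all space-time frequencies are at most $R$. If the $j$-th one is at least $R/2$, then $\la\xi\ra\la\tau-\varphi_j(\xi)\ra\ges R^c$ there. Take $\epsilon'<c\epsilon$ and sum over $j$ and dyadic $R$.
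\end{proof}

\subsection{Notation}
We write $A\les B$ for $A\le CB$, and $A\approx B$ if also $B\les A$. The function $\psi_\varrho$ is the indicator of $B(0,\varrho)$ divided by its volume. A Nash manifold or map is one that is smooth and semialgebraic. When we work with a sequence of data, its index is $i$ and is often suppressed. Constants never depend on $i$.

\section{Restating the problem}\label{SR}

\subsection{From submanifolds to weights}

\begin{proof}[Proof of Theorem \ref{mainT} from Theorem \ref{mainW}]
After a dilation we may assume that the $\Sigma_j$ take values in $B(0,\frac1{2s})$ and that $R$ is large. Cut the domains into cubes of side $\approx R^{-\epsilon}$. At the cost of $R^{C\epsilon}$, it suffices to treat one cube $Q_j$ for each $j$, and we restrict $\sigma_j$ accordingly. On $Q_j$ the map $\Sigma_j$ is within $1/R$ of a Taylor polynomial $\tilde\Sigma_j$ of degree $O(1/\epsilon)$. Let $\tilde\sigma_j$ be the image of Lebesgue measure on $Q_j$ under $\tilde\Sigma_j$, and put
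\[
\phi(\xi)=R^d(1+R^2|\xi|^2)^{-d},\qquad w_j=\tilde\sigma_j*\phi\approx\sigma_j*\phi\ges\sigma_j*\psi_{1/R}.
\]
The measure $w_j\,d\xi$ is the image of $\{(u,h,t):u\in Q_j,\ 0<t<\phi(h)\}$ under the map $\tilde\Sigma_j(u)+h$. Hence {\bf C1} and {\bf C2} hold with $m=m(\epsilon)$. Let $k=s+1$ and $w_k=1$.

Write $(|f_j|\sigma_j)*\psi_{1/R}=g_jw_j$. By Cauchy--Schwarz, $\|g_j\|_{L^2(\mu_j)}\les\|f_j\|_{L^2(\sigma_j)}$. Since $\widehat{\psi_{1/R}}\ge\frac12$ on $B(0,R)$, Plancherel's theorem bounds the left side of \eqref{mainE} by
\[
C\|g_1w_1*\dots*g_sw_s\|_{L^2}=C\sup_{\|g_k\|_{L^2}=1}|\Lambda(g_1,\dots,g_k)| .
\]
All the functions may be taken to be supported in $B(0,1)$, so it remains to check that $\kappa\les K(R)$.

Integrating out $\xi_k$ gives $\kappa^2\le\sup|B|^{-1}\prod_{j\le s}\mu_j(\zeta_j+B)$. Let $B_0$ be the closed ball of radius $1/R$ and $B'=B+B_0$. We have $\phi\les\phi*\psi_{1/R}$ and $|(h+B)\cap B_0|\le|B\cap B_0|\les|B||B_0|/|B'|$ for all $h$. Therefore
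\[
\mu_j(\zeta+B)\les\frac{|B|}{|B'|}\sup_{\zeta'}\sigma_j(\zeta'+B'),
\]
and $\kappa\les K(R)$ follows.
\end{proof}

\subsection{Extremal bodies}

\begin{defin}
For a body $B\subset\overline{B(0,1)}$, let $A(B)$ be the best constant in
\[
|\Lambda(f_1,\dots,f_k)|\le A(B)\prod_j\|f_j\|_{L^2(\mu_j)}
\]
for functions $f_j$ supported in $(\zeta_j+B)\cap B(0,1)$, with arbitrary $\zeta_j$. We call $B$ \emph{$\epsilon$-extremal} if $A(B')\le2(|B'|/|B|)^\epsilon A(B)$ for all bodies $B'\subset B$.
\end{defin}

\begin{prop}\label{keyP}
For all $\epsilon,\eta>0$ there is $R_0=R_0(\epsilon,\eta,m,k,d)$ with the following property. Under the hypotheses of Theorem \ref{mainW}, if $R\ge R_0$ and $B$ is $\epsilon$-extremal, then $A(B)\le R^\eta\kappa$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{mainW} from Proposition \ref{keyP}]
Let $A=A(\overline{B(0,1)})$. Young's inequality and {\bf C2} give $A(B)\le R^C|B|^{(k-2)/2}$. Testing on the unit ball gives $A,\kappa\ge R^{-C}$. This settles the case of bounded $R$.

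Let $\epsilon\le\frac14$, and choose $B$ for which $A(B)|B|^{-\epsilon}$ is at least half its supremum. Then $B$ is $\epsilon$-extremal. The bounds just stated force $|B|\ge R^{-C'}$, with $C'$ independent of $\epsilon$. Hence $A\les|B|^{-\epsilon}A(B)\le R^{C'\epsilon+\eta}\kappa$.
\end{proof}

\subsection{Tools from real algebraic geometry}
We use the basic properties of semialgebraic sets from \cite{BCR}, including the existence of semialgebraic choice functions of bounded complexity. We also need the following four facts.
\begin{enumerate}[(F1)]
\item Let $g$ be a semialgebraic map on a set $I$. Up to a subset of smaller dimension, $I$ is a finite union of relatively open Nash manifolds, on each of which $g$ is a Nash submersion with connected fibers onto a Nash manifold that has a global chart. This follows from cylindrical decomposition of the graph \cite{BCR}. We say that a property holds \emph{generically} if it holds on each piece of such a decomposition.
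\item A Hausdorff limit of compact semialgebraic sets of bounded complexity is semialgebraic \cite{LS}.
\item Let $\nu$ be a Borel measure on $\R^b$ of mass at most $1$, and let $D\ge1$. There is a non-zero polynomial $P$ of degree at most $D$ such that each component of $\{P\ne0\}$ has measure $O(D^{-b})$. For densities this is in \cite{Gu2}. The general case follows by mollifying $\nu$ and taking a limit of normalized polynomials.
\item If $P$ has degree at most $D$, a semialgebraic subset of $\R^b$ of bounded complexity and dimension at most $l$ meets $O(D^l)$ components of $\{P\ne0\}$. This is \cite[Theorem A.2]{SoTa}, applied to the Zariski closure.
\end{enumerate}

\section{Semialgebraic measures at small scales}\label{SM}

\subsection{Tame functions}
Given a finite set $\calP$ of polynomials on $\R^N$, write $y\sim_My'$ if each $P\in\calP$ either vanishes at both points or satisfies $M^{-1}\le P(y)/P(y')\le M$. A Borel function $F:\R^N\to[0,\infty]$ is \emph{tame} if there is a set $\calP$ such that, for every $M$, we have $F(y)\le C_MF(y')$ whenever $y\sim_My'$.

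\begin{lema}\label{Ltame}
Non-negative semialgebraic functions are tame. If $F(y,t)$ is tame on $\R^N\times\R$, then $\int F(y,t)\,dt$ is tame.
\end{lema}

\begin{proof}
Let $F\ge0$ be semialgebraic. On each set of a finite semialgebraic partition it satisfies an equation $\sum_la_lF^l=0$, whose polynomial coefficients have no common zero there. Where $F\neq0$, the largest term is comparable to another one, so $F\approx|a_l/a_{l'}|^{1/(l'-l)}$ for some $l\ne l'$. Refine the partition according to whether $F=0$ and according to $(l,l')$. Take for $\calP$ the $a_l$ and the polynomials that define the partition.

Now let $F(y,t)$ be tame with respect to $\calP$. Factor each $P\in\calP$ as $a_P(y)\prod_l(t-z_{P,l}(y))$. Let $\theta_1(y)<\dots<\theta_J(y)$ be the distinct real parts of all the roots. Partition $\R^N$ into finitely many semialgebraic sets on which the following data are constant: the degrees in $t$, the signs of the $a_P$, which roots are real, and which $\theta$ is the real part of each root. On these sets $|a_P|$, $|\operatorname{Im}z_{P,l}|$ and the gaps between the $\theta$'s are semialgebraic.

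By the first part there is a finite set of polynomials in $y$ such that $y\sim_My'$ forces $y$ and $y'$ to lie in the same set and all these quantities to be comparable. Let $h:\R\to\R$ be piecewise linear, send each $\theta_l(y)$ to $\theta_l(y')$, and have slope $1$ near infinity. It is increasing and bi-Lipschitz, with a constant depending only on $M$. Since $|t-z|\approx|t-\operatorname{Re}z|+|\operatorname{Im}z|$, we get $(y,t)\sim_{M'}(y',h(t))$ for all $t$, where $M'$ depends only on $M$. Hence
\[
\int F(y,t)\,dt\les_M\int F(y',h(t))\,dt\les_M\int F(y',t)\,dt. \qedhere
\]
\end{proof}

It follows that, for measures of complexity at most $m$, the quantity $\mu(B(\xi,\varrho))$ is a tame function of $\xi$, $\varrho$ and the coefficients that define $\mu$. Thus for each such $\mu$ it is tame in $(\xi,\varrho)$. The number of polynomials, their degrees and the constants $C_M$ are bounded in terms of $m$, $d$ and $M$.

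We shall use tameness twice together with the following remark. A polynomial of bounded degree in one variable varies by a bounded factor on any interval whose distance from its complex roots is at least a fixed multiple of the length of the interval.

\subsection{A stratification adapted to a sequence of measures}

\begin{lema}\label{Lstrat}
Let $(\mu^i)$ be a sequence of semialgebraic measures of complexity at most $m$, and let $\Omega$ be an open ball. After passing to a subsequence, there is a finite partition of $\Omega$ into Nash manifolds, called strata, with the following property. For each point $\xi^*$ of a stratum $Z$ and each $L\ge1$ there is $r_0>0$ such that
\begin{equation}\label{inv}
\mu^i(B(\xi,\varrho))\le C\mu^i(B(\xi+v,4\varrho))
\end{equation}
whenever $i\ge1/r_0$, $|\xi-\xi^*|\le r_0$, $\varrho\le r_0$, $v\in T_{\xi^*}Z$ and $|v|\le L\varrho$. The constant $C$ depends only on $m$ and $d$.
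\end{lema}

It is essential that $C$ does not depend on $L$.

\begin{proof}
Let $\calP^i$ be the set of non-zero polynomials in $(\xi,\varrho)$ with respect to which $\mu^i(B(\xi,\varrho))$ is tame. Expand them in powers of $\varrho$, and let $P^i(\xi)$ be the product of all the non-zero coefficients. The degree of $P^i$ is bounded. Define
\[
\Gamma^i_M=\Big\{\Big(\xi,\frac{\nabla\log|P^i|(\xi)}{|\nabla\log|P^i|(\xi)|}\Big):\ \xi\in\Omega,\ P^i(\xi)\ne0,\ |\nabla\log|P^i|(\xi)|\ge M\Big\}.
\]
By a diagonal argument we may assume that, for each integer $M\ge1$, the closures of these sets converge as $i\to\infty$ to a compact set $\Gamma_M$, possibly empty. The set $\Gamma=\bigcap_M\Gamma_M$ is the limit of the closures of $\Gamma^i_{M_i}$ if $M_i\to\infty$ slowly enough. By (F2) it is semialgebraic.

\emph{Step 1: $\omega\cdot\xi'=0$ along every semialgebraic $C^1$ curve $(\xi(t),\omega(t))$ in $\Gamma$.}
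Otherwise we may assume that $\omega\cdot\xi'\ge c>0$ on $[0,1]$. Choose semialgebraic maps $(\xi^i,\omega^i):[0,1]\to\Gamma^i_{M_i}$ of bounded complexity which converge uniformly to the curve. Apart from boundedly many points they are $C^1$, and each component of $\xi^i-\xi$ has boundedly many intervals of monotonicity. Hence $\int|(\xi^i)'-\xi'|\,dt\to0$.

The set where $\omega^i\cdot(\xi^i)'<c/2$ therefore has measure tending to zero, and it has boundedly many components. So there are intervals of length $\ges1$ on which
\[
\frac d{dt}\log|P^i(\xi^i(t))|\ge\frac c2M_i\to\infty .
\]
But the functions $|P^i(\xi^i(t))|$ belong to one semialgebraic family. By Lemma \ref{Ltame} and the remark following it, they vary by a bounded factor on some subinterval of length $\ges1$. This is a contradiction.

\emph{Step 2: construction of the strata.}
Let $Z\subset\Omega$ be a Nash manifold. Consider the points $\xi\in Z$ for which some $(\xi,\omega)\in\Gamma$ has $\omega$ not normal to $Z$. If this set had interior in $Z$, a choice of $\omega$ would be $C^1$ on an open subset, and a suitable curve would contradict Step 1. So its closure in $Z$ has smaller dimension. Start from $Z=\Omega$, remove this closure, partition it into Nash manifolds, and repeat. We obtain a finite partition such that
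\begin{equation}\label{conormal}
(\xi,\omega)\in\Gamma,\ \xi\in Z\quad\Longrightarrow\quad\omega\perp T_\xi Z .
\end{equation}

\emph{Step 3: proof of \eqref{inv}.}
Suppose that no $r_0$ works. Then, along a subsequence, \eqref{inv} fails at points $\xi_i\to\xi^*$ with radii $\varrho_i\to0$ and vectors $\varrho_iv_i$, where $v_i\to v\in T_{\xi^*}Z$. We pass to further subsequences, so that all the normalized polynomials below converge.

Let $Q\ne0$ be the limit of $P^i(\xi_i+\varrho_iy)$, normalized to have coefficients of norm one. At a point $y$ where $Q\ne0$ and $\nabla Q\ne0$, the gradient of $\log|P^i|$ at $\xi_i+\varrho_iy$ tends to infinity. Its direction converges to that of $\nabla\log|Q|(y)$. By \eqref{conormal}, $\partial_vQ=0$. Degrees in the direction $v$ add under multiplication, so the normalized limit of each factor of $P^i$ is also invariant under translation by $v$.

For $P\in\calP^i$, the normalized limit of $P(\xi_i+\varrho_iy,\varrho_it)$ is a polynomial in $t$ whose coefficients are multiples of these limits. It is therefore invariant under $y\mapsto y+v$. Choose $|y|<1$ and $2<t<3$ at which none of these finitely many limits vanishes. For large $i$ we have
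\[
(\xi_i+\varrho_iy,\varrho_it)\sim_2(\xi_i+\varrho_i(y+v_i),\varrho_it),
\]
and consequently
\[
\mu^i(B(\xi_i,\varrho_i))\le\mu^i(B(\xi_i+\varrho_iy,\varrho_it))\le C_2\,\mu^i(B(\xi_i+\varrho_iv_i,4\varrho_i)).
\]
This is \eqref{inv} with $C=C_2$, a contradiction.
\end{proof}

\subsection{A Harnack inequality for transversal convolutions}
Consider sequences of measures $d\mu_j=w_j\,d\xi$, $j\in J\subset\{1,\dots,k\}$, stratified as in Lemma \ref{Lstrat}, and a sequence $R\to\infty$. Fix points $\xi_j^*\in\Omega$, and let $T_j$ be the tangent space of the stratum of $\mu_j$ at $\xi_j^*$. Assume that, in a fixed neighborhood of $\xi^*_j$ and for large $i$, we have $w_j(\xi)\le m\,w_j(\xi')$ when $|\xi-\xi'|\le R^{-m}$. Let $h^J_r$ be the convolution of the functions $w_j1_{B(\xi_j^*,r)}$, $j\in J$, and put $\xi_J^*=\sum_{j\in J}\xi_j^*$.

\begin{lema}\label{LH}
Assume that $\sum_{j\in J}T_j=\R^d$. There is $c\in(0,1)$ such that, for every $\eta>0$ and every sufficiently small $r>0$,
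\[
\sup h^J_{cr}\le R^\eta\inf_{B(\xi_J^*,cr)}h^J_r\qquad\text{for all large }i .
\]
\end{lema}

\begin{proof}
Fix a large number $\ell$. Below, ``small'' and ``large'' depend on $\ell$, but the constants do not. Write $\mu_{j,t}$ for the restriction of $\mu_j$ to $B(\xi_j^*,t)$, and put $d\nu_t=h^J_t\,d\xi$ and
\[
N(t,\varrho,\xi)=\varrho^{-d}\nu_t(B(\xi,\varrho)).
\]
Let $\varrho,\varrho'$ have ratio between $1/\ell$ and $\ell$, let $\bar\varrho$ be the larger of the two, and let $|\xi-\xi'|\le\bar\varrho$. We claim that, if $t$ and $\bar\varrho$ are small and $i$ is large, then
\begin{equation}\label{step}
N(t,\varrho,\xi)\le C\,N(t+C\bar\varrho,\varrho',\xi').
\end{equation}

Put $\delta=\min(\varrho,\varrho')/(12k)$, and take $y\in B(\xi,\varrho)$ and $y'\in B(\xi',\varrho'/2)$. Write $y'-y=\sum_jv_j$ with $v_j\in T_j$ and $|v_j|\les\bar\varrho\les\ell\delta$. By \eqref{inv},
\[
(\mu_{j,t}*\psi_\delta)(z)\les(\mu_{j,t+C\bar\varrho}*\psi_{4\delta})(z+v_j)\qquad\text{for all }z .
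\]
Convolve these inequalities and integrate over $B(y,(k+1)\delta)$. This gives
\[
\nu_t(B(y,\delta))\les\nu_{t+C\bar\varrho}(B(y',6k\delta)).
\]
The average of the right side over $y'$ is $\les(\delta/\varrho')^d\,\nu_{t+C\bar\varrho}(B(\xi',\varrho'))$. Covering $B(\xi,\varrho)$ by $O((\varrho/\delta)^d)$ balls $B(y,\delta)$ proves \eqref{step}.

Let $\varrho_0=R^{-m}$. Translating one factor of the convolution and using the hypothesis on $w_j$, we find
\[
h^J_t(\xi)\les N(t+\varrho_0,\varrho_0,\xi),\qquad N(t,\varrho_0,\xi)\les h^J_{t+\varrho_0}(\xi).
\]

Now let $\xi$ lie in the support of $h^J_{cr}$ and let $\xi'\in B(\xi_J^*,cr)$. Then $|\xi-\xi'|\le\varrho_1:=2kcr$. Join $\varrho_0$ to $\varrho_1$ by a geometric sequence with ratio between $\sqrt\ell$ and $\ell$. It has $O(\log R/\log\ell)$ terms. Apply \eqref{step} going up this sequence at $\xi$, then once at scale $\varrho_1$ to move to $\xi'$, and then going down at $\xi'$.

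The parameter $t$ starts at $cr$ and increases in total by $O(\varrho_1)$. It therefore stays below $r$ if $c$ is small enough, independently of $\ell$. We obtain $h^J_{cr}(\xi)\le C^{\log R/\log\ell}h^J_r(\xi')$, and it remains to choose $\ell$ large in terms of $\eta$.
\end{proof}

\section{The second fundamental form and flat fibrations}\label{SF}

Suppose that for each $j=1,\dots,k$ we are given a finite partition of a ball $\Omega$ into Nash manifolds. In case (i) of Theorem \ref{mainW}, suppose that the $k$-th partition has the single stratum $\Omega$. Let
\[
\Delta=\{(\xi_1,\dots,\xi_k)\in\Omega^k:\xi_1+\dots+\xi_k=0\}.
\]
At a point of $\Delta$, let $T_j$ be the tangent space at $\xi_j$ of the stratum of the $j$-th partition. We call the point \emph{regular} if $\{1,\dots,k\}$ is a disjoint union $J\cup J'$ with $\sum_{j\in J}T_j=\sum_{j\in J'}T_j=\R^d$.

\begin{prop}\label{PF}
Assume (i), (ii) or (iii) of Theorem \ref{mainW}, and let $I\subset\Delta$ be semialgebraic. Generically, either all points of $I$ are regular, or there are a Nash submersion $\pi:I\to\R^b$ and integers $b_1,\dots,b_k$ such that:
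\begin{enumerate}[\rm(a)]
\item for each fiber of $\pi$ there is $x\ne0$ such that all the functions $x\cdot\xi_j$ are constant on the fiber;
\item for all $j$ and $\zeta$, the set $\pi(I\cap\{\xi_j=\zeta\})$ has dimension at most $b-b_j$;
\item $b_1+\dots+b_k\ge2b$.
\end{enumerate}
\end{prop}

\begin{proof}
By (F1) we may assume that $I$ is a Nash manifold and that each coordinate $\xi_j$ is a submersion of $I$ onto a Nash manifold $Z_j$ contained in one stratum. Let $d_j=\dim Z_j$, and write $TZ_j\subset T_j$ for the tangent space at $\xi_j$. We may also assume that $W=\sum_jTZ_j$ has constant dimension. Since $\sum_jd\xi_j=0$ on $I$, any $k-1$ of the spaces $TZ_j$ already span $W$.

\emph{Case 1: $W\ne\R^d$.}
Generically $W^\perp$ is a graph over a fixed set of coordinates. Let $x\in W^\perp$ be the vector for which those coordinates are $(1,0,\dots,0)$. Those coordinates of $dx(u)$ vanish for every $u\in TI$, so
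\begin{equation}\label{slice}
dx(u)\in W^\perp\quad\Longrightarrow\quad dx(u)=0 .
\end{equation}
Generically $x$ is a submersion with connected fibers onto a manifold of some dimension $b$. Let $\pi$ be $x$ followed by a chart. Along a fiber we have $d(x\cdot\xi_j)=x\cdot d\xi_j=0$, which proves (a). Generically the numbers
\[
b_j=b-\dim dx(\ker d\xi_j)
\]
are constant, and then (b) holds.

To prove (c), let $H_j$ be the second fundamental form of $Z_j$ in the normal direction $x$. It is a symmetric bilinear form on $TZ_j$. Differentiating the relation $x\perp TZ_j$ along $u\in TI$ gives
\begin{equation}\label{wein}
dx(u)\cdot v=-H_j(d\xi_j(u),v),\qquad v\in TZ_j .
\end{equation}
Consider the restriction map from the $b$-dimensional space $dx(TI)$ to $(TZ_j)^*$. By \eqref{wein} it vanishes on $dx(\ker d\xi_j)$. Its image has dimension $\rank H_j$, because $d\xi_j$ is onto. Hence
\[
b_j\ge\rank H_j .
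\]

The form $H=H_1\oplus\dots\oplus H_k$ is non-degenerate on $V=\bigoplus_jTZ_j/\ker H_j$. Let $U\subset V$ be the image of $TI$ under $u\mapsto(d\xi_j(u))_j$. By \eqref{wein} and \eqref{slice} the kernel of this map is $\ker dx$, so $\dim U=b$. Moreover, for $u,u'\in TI$,
\[
\sum_jH_j(d\xi_j(u),d\xi_j(u'))=-dx(u)\cdot\sum_jd\xi_j(u')=0 .
\]
Thus $U$ is isotropic for $H$, and $2b\le\dim V=\sum_j\rank H_j\le\sum_jb_j$.

\emph{Case 2: $W=\R^d$ and $\sum_jd_j\le2d$.}
The space $TI$ lies in the kernel of the surjective sum map $\bigoplus_jTZ_j\to\R^d$. So
\[
\dim I\le\sum_jd_j-d\le\frac12\sum_jd_j.
\]
Let $\pi$ be a chart of $I$, and take $b=\dim I$ and $b_j=d_j$. The fibers of $\pi$ are points, and (a)--(c) hold.

\emph{Case 3: $W=\R^d$ and $\sum_jd_j>2d$.}
We show that every point is regular. This is clear if $T_j=\R^d$ for some $j$, since the other $k-1$ spaces span. That is so in case (i), and also when $d=1$. It is so in case (iii), where $d_1+d_2+d_3\ge7$ forces some $d_j=3$.

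There remains the case $d=2$ with all $d_j\le1$. Then at least five of the $TZ_j$ are lines. Since any $k-1$ of the spaces span, each line is transversal to at least two others. If two of the lines coincide, pair them with two lines transversal to them. Otherwise pair any four. Either way we get two disjoint spanning pairs.
\end{proof}

The argument in Case 3 breaks down for $d=4$ and $k=3$. An example is given by the hypersurfaces $\tau=Q(\xi)/M_j$, where $Q$ is a non-degenerate indefinite quadratic form on $\R^3$ and $M_1+M_2+M_3=0$. Their resonant triples form a set of dimension $5$, along which the three normals are coplanar. We do not know whether Theorem \ref{mainW} holds for all $d$ and $k$.

\section{The limit measure and the induction argument}\label{SI}

\begin{proof}[Proof of Proposition \ref{keyP}]
Suppose that the proposition fails. Then there is a sequence of weights, with $R\to\infty$, and of $\epsilon$-extremal bodies $B$ such that
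\begin{equation}\label{bad}
A(B)>R^\eta\kappa .
\end{equation}
Choose admissible functions $f_j\ge0$ with $\|f_j\|_{L^2(\mu_j)}=1$ and $\Lambda(f_1,\dots,f_k)\ge A(B)/2$.

\emph{Step 1: normalization.}
Pick points $\zeta_j$ with $\sum_j\zeta_j=0$ at which the $f_j$ are non-zero, and translate the $j$-th variable by $\zeta_j$. Then each $f_j$ is supported in $2B$. By John's theorem, a linear map applied to all the variables brings us to
\[
\overline{B(0,1)}\subset B\subset\overline{B(0,\sqrt d)}.
\]
This map multiplies $\kappa$ and all the constants $A(B')$ by the same factor. It preserves {\bf C1}, and it preserves the constancy of $w_k$ in case (i).

The inverse map is a contraction, since the original body lay in the unit ball. So the unit neighborhood of the support of $f_j$ comes from a subset of the original ball $B(0,2)$. In that neighborhood we still have $w_j(\xi)\le m\,w_j(\xi')$ for $|\xi-\xi'|\le R^{-m}$, and balls contained in it may be used to test $\kappa$.

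Apply Lemma \ref{Lstrat} to each $\mu_j$ with $\Omega=B(0,3\sqrt d)$. In case (i), \eqref{inv} is trivial for $\mu_k$, and we use the single stratum $\Omega$.

Let $\lambda^i$ be the probability measure on $\Delta$ proportional to the integrand of $\Lambda(f_1,\dots,f_k)$. After passing to a subsequence, $\lambda^i$ converges weakly to a probability measure $\lambda$ on $\Delta$. Likewise $f_j^2\mu_j$ converges to a probability measure $\nu_j$. We shall prove that $\lambda=0$, which is absurd.

\emph{Step 2: thin slabs.}
Suppose that the Borel sets $Y_1,\dots,Y_k$ lie in slabs $\{|v\cdot\xi-c_j|<\delta\}$ with a common unit normal $v$. We claim that
\begin{equation}\label{slab}
\lambda(Y_1\times\dots\times Y_k)\les\delta^\epsilon\prod_j\nu_j(Y_j)^{1/2}.
\end{equation}
Let $B'=B\cap\{|v\cdot\xi|\le\delta\}$, so that $|B'|\les\delta|B|$. The intersection of $2B$ with each slab is covered by $O(1)$ translates of $B'$. Since $B$ is $\epsilon$-extremal, for open subsets $O_j$ of the slabs we have
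\[
\Lambda(f_11_{O_1},\dots,f_k1_{O_k})\les\delta^\epsilon A(B)\prod_j\|f_j1_{O_j}\|_{L^2(\mu_j)} .
\]
Letting $i\to\infty$ gives $\lambda(\prod_jO_j)\les\delta^\epsilon\prod_j\nu_j(\overline{O_j})^{1/2}$. This implies \eqref{slab} for compact sets, and then for Borel sets by inner regularity.

\emph{Step 3: no regular point lies in the support of $\lambda$.}
Suppose that $(\xi_1^*,\dots,\xi_k^*)$ is such a point, with associated sets $J$ and $J'$. The distance from $\xi_j^*$ to the support of $f_j$ tends to zero. So Lemma \ref{LH} applies to both $J$ and $J'$, with $\eta/8$ in place of $\eta$ and with a common value of $c$.

The functions $r\mapsto\mu_j(B(\xi_j^*,r))$ are tame with respect to boundedly many polynomials of bounded degree. Fix a sufficiently long finite list of small, widely separated values of $r$. For each $i$, one of them is such that no root of these polynomials has modulus in $[cr/2,2r]$. After passing to a subsequence we therefore have a fixed small $r$ with
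\begin{equation}\label{doub}
\mu_j(B(\xi_j^*,r))\les\mu_j(B(\xi_j^*,cr)),\qquad j=1,\dots,k .
\end{equation}
For the rest of this step the constants may depend on $c$ and $r$. Put $\mathcal H=\sup h^J_{cr}\cdot\sup h^{J'}_{cr}$, and let $\tilde f_j$ be the restriction of $f_j$ to $B(\xi_j^*,cr)$. By Cauchy--Schwarz, the convolution of the functions $\tilde f_jw_j$, $j\in J$, has $L^2$ norm at most $(\sup h^J_{cr})^{1/2}$. The same holds for $J'$. Hence
\begin{equation}\label{upper}
\Lambda(\tilde f_1,\dots,\tilde f_k)\le\mathcal H^{1/2}.
\end{equation}

On the other hand $\xi_{J'}^*=-\xi_J^*$, so Lemma \ref{LH} gives
\[
\Lambda(1_{B(\xi_1^*,r)},\dots,1_{B(\xi_k^*,r)})=\int h^J_r(\xi)h^{J'}_r(-\xi)\,d\xi\ges R^{-\eta/4}\mathcal H .
\]
The function $h^J_{cr}$ has bounded support and integral $\prod_{j\in J}\mu_j(B(\xi_j^*,cr))$, and similarly for $J'$. Together with \eqref{doub} this shows that $\prod_j\mu_j(B(\xi_j^*,r))\les\mathcal H$. It follows that $\kappa\ges R^{-\eta/4}\mathcal H^{1/2}$.

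By \eqref{upper} and \eqref{bad}, we get $\Lambda(\tilde f_1,\dots,\tilde f_k)\les R^{-3\eta/4}A(B)$. So $\lambda$ vanishes on a neighborhood of the point, a contradiction.

\emph{Step 4: $\lambda(I)=0$ for every semialgebraic $I\subset\Delta$.}
We argue by induction on $\dim I$. By the induction hypothesis we may discard subsets of smaller dimension. By Proposition \ref{PF} and Step 3, we may then assume that $I$ carries a submersion $\pi:I\to\R^b$ satisfying (a)--(c). It suffices to show that $\lambda(G)=0$ for every compact $G\subset I$. The constants below may depend on $I$ and $G$, but not on the parameters $\delta$, $D$ and $M$.

Let $\delta>0$. By (a) and compactness there is $\delta'>0$ with the following property: if $G'\subset G$ and $\pi(G')$ has diameter at most $\delta'$, then the $k$ coordinate projections of $G'$ lie in parallel slabs as in Step 2. If $b=0$, this and \eqref{slab} give $\lambda(G)\les\delta^\epsilon$, and we are done.

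Suppose that $b\ge1$, and let $D$ be large. Apply (F3) to $\pi_*(\lambda|_G)$, and multiply the resulting polynomial by the equations of $O(D)$ coordinate hyperplanes. We obtain a polynomial $P$ of degree $O(D)$ such that every component $O$ of $\{P\ne0\}$ which meets $\pi(G)$ has diameter at most $\delta'$ and satisfies
\[
\lambda(G^O)\les D^{-b},\qquad G^O:=G\cap\pi^{-1}(O).
\]
There are $O(D^b)$ components. Since $\pi$ is a submersion, $\pi^{-1}(\{P=0\})$ has smaller dimension than $I$, so it is $\lambda$-null.

Let $Y_j^O$ be the $j$-th coordinate projection of $G^O$. By (b) and (F4), each point lies in $O(D^{b-b_j})$ of the sets $Y_j^O$. Thus
\[
\sum_O\nu_j(Y_j^O)\les D^{b-b_j}.
\]
Given $M\ge1$, call $O$ \emph{heavy} if $\nu_j(Y_j^O)>MD^{-b_j}$ for some $j$. There are $O(D^b/M)$ heavy components, and their total contribution to $\lambda(G)$ is $O(1/M)$. For every other component, \eqref{slab} and (c) give
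\[
\lambda(G^O)\les\delta^\epsilon M^{k/2}D^{-(b_1+\dots+b_k)/2}\le\delta^\epsilon M^{k/2}D^{-b}.
\]
Summing over the components, we find
\[
\lambda(G)\les M^{-1}+\delta^\epsilon M^{k/2}.
\]
Let $\delta\to0$ and then $M\to\infty$. This shows that $\lambda(G)=0$ and completes the induction.

Taking $I=\Delta$ gives $\lambda=0$, the desired contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BLL} J.-G. Bak, J. Lee and S. Lee, \emph{Bilinear restriction estimates for surfaces of codimension bigger than 1}, Anal. PDE \textbf{10} (2017).

\bibitem{Be1} I. Bejenaru, \emph{Optimal bilinear restriction estimates for general hypersurfaces and the role of the shape operator}, arXiv:1601.01000.

\bibitem{Be2} I. Bejenaru, \emph{The almost optimal multilinear restriction estimate for hypersurfaces with curvature: the case of $n-1$ hypersurfaces in $\R^n$}, arXiv:2002.12488.

\bibitem{BC} I. Bejenaru and T. Chan, \emph{The $(n-1)$-linear restriction estimate in $\R^n$ with degenerate curvature}, arXiv:2610.20909.

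\bibitem{BHT} I. Bejenaru, S. Herr and D. Tataru, \emph{A convolution estimate for two-dimensional hypersurfaces}, Rev. Mat. Iberoam. \textbf{26} (2010).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006).

\bibitem{BCW} J. Bennett, A. Carbery and J. Wright, \emph{A non-linear generalisation of the Loomis--Whitney inequality and applications}, Math. Res. Lett. \textbf{12} (2005).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{CMP} Z. Cao, C. Miao and Y. Pang, \emph{Sharp restriction estimates for some degenerate higher codimensional quadratic surfaces}, arXiv:2404.09020.

\bibitem{CC} L. Chiantini and C. Ciliberto, \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000).

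\bibitem{Dr} S. W. Drury, \emph{Restrictions of Fourier transforms to curves}, Ann. Inst. Fourier \textbf{35} (1985).

\bibitem{DV} J. Duncan and A. Vargas, \emph{Sharp $L^4$ restriction estimates for surfaces of codimension two in $\R^5$}, arXiv:2607.16113.

\bibitem{FK} D. Foschi and S. Klainerman, \emph{Bilinear space-time estimates for homogeneous wave equations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

\bibitem{Gr} A. Greenleaf, \emph{Principal curvature and harmonic analysis}, Indiana Univ. Math. J. \textbf{30} (1981).

\bibitem{Gre} P. T. Gressman, \emph{On the Oberlin affine curvature condition}, Duke Math. J. \textbf{168} (2019).

\bibitem{Gu1} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. \textbf{158} (2015).

\bibitem{Gu2} L. Guth, \emph{A restriction estimate using polynomial partitioning}, J. Amer. Math. Soc. \textbf{29} (2016).

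\bibitem{GK} L. Guth and N. H. Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. \textbf{181} (2015).

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, 1983.

\bibitem{IM} I. A. Ikromov and D. M\"uller, \emph{Fourier restriction for hypersurfaces in three dimensions and Newton polyhedra}, Ann. of Math. Stud. \textbf{194}, Princeton, 2016.

\bibitem{Io} A. Iosevich, \emph{Fourier transform, $L^2$ restriction theorem, and scaling}, Boll. Unione Mat. Ital. (8) \textbf{2-B} (1999).

\bibitem{Lee} S. Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. \textbf{358} (2006).

\bibitem{LS} J.-M. Lion and P. Speissegger, \emph{A geometric proof of the definability of Hausdorff limits}, Selecta Math. \textbf{10} (2004).

\bibitem{Ob} D. M. Oberlin, \emph{Convolution with measures on hypersurfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{129} (2000).

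\bibitem{SoTa} J. Solymosi and T. Tao, \emph{An incidence theorem in higher dimensions}, Discrete Comput. Geom. \textbf{48} (2012).

\bibitem{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton, 1993.

\bibitem{Ta1} T. Tao, \emph{Multilinear weighted convolution of $L^2$ functions, and applications to nonlinear dispersive equations}, Amer. J. Math. \textbf{123} (2001).

\bibitem{Ta2} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem{Te} F. Temur, \emph{The $(n-2)$-linear restriction estimate in $\R^n$}, arXiv:2610.25907.

\bibitem{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. \textbf{153} (2001).

\end{thebibliography}

\end{document}
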